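\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{amsthm}

\def\E{\mathbf{E}}
\def\1{\mathbf{1}}
\def\CC{\mathcal{C}}
\def\ep{\epsilon}
\def\de{\delta}
\def\ka{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}

\begin{document}
\title{On fully mixed fractional derivatives, interrupted Markov processes
and the solution of Davidson's oscillation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the return probabilities $p(t)=p_{ii}(t)$ of any standard continuous-time Markov chain,
and more generally all standard $p$-functions, satisfy $p(t)\le e^{p(s)-1}$ for $s\le t$.
The inequality is sharp, and we find all cases of equality. This solves the Markov oscillation
problem, which goes back to Davidson (1968). In particular, the oscillation constant equals $1/e$.
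We treat $p$ as the solution of an equation with a fully mixed Riemann-Liouville derivative,
that is, with the generator of a decreasing process killed at a boundary.
The jumps that try to cross the boundary yield an entropy inequality,
which we combine with a variation of the kernel of the derivative.
\end{abstract}

\section{Introduction}

Standard sources on Markov transition functions and regenerative phenomena are the books
\cite{Chung}, \cite{Ki72} and \cite{KeHa}, and the survey \cite{Ki06}. Subordinators are treated
in \cite{Bert}, and Volterra equations in \cite{GLS}.

Our purpose is to find out how far the return probability $p(t)=p_{ii}(t)$ of a Markov chain
can rise after it has fallen to a given level. The question is usually posed for the larger class of
Kingman's standard $p$-functions and is known as the Markov oscillation problem.
One asks for the set of possible pairs $m=\min_{[0,1]}p$, $M=p(1)$, called Davidson's diagram,
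and in particular for
\begin{equation}
\label{eqdefnu}
I(M)=\inf\{\min_{[0,1]}p : \, p(1)=M\}, \qquad \nu_0=\inf\{M: I(M)>0\}.
\end{equation}

Davidson \cite{Dav} and Blackwell and Freedman \cite{BlFr} showed that $\nu_0\le 3/4$.
An example due to Davidson has $M=e^{m-1}$, so that $\nu_0\ge 1/e$. It led to the conjecture
that $\nu_0=1/e$, and to the stronger conjecture that $M\le e^{m-1}$ always.
Bloomfield \cite{Bloom} proved that $M\le 1+m\log m$. The upper bound for $\nu_0$ was later lowered
by Griffeath, Joshi, Zou, Dai and others, see \cite{Grif}, \cite{Joshi}, \cite{Zou},
\cite{DaiRen} and \cite{Ki06}. The best estimate known to us is $\nu_0\le 1/2$.

We prove both conjectures. Namely, every standard $p$-function satisfies
\begin{equation}
\label{eqmain}
p(t)\le e^{p(s)-1}, \qquad 0\le s\le t,
\end{equation}
so that $I(M)=\max(0,1+\log M)$ and $\nu_0=1/e$ (Theorem \ref{thdav}).

The point of view comes from Kolokoltsov \cite{Ko15}, who identified the Caputo and
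Riemann-Liouville (RL) derivatives with the generators of processes that are, respectively,
interrupted and killed at a boundary, and so extended them to arbitrary jump kernels.
By Kingman's representation \cite{Ki64}, a $p$-function is annihilated by such a fully mixed RL derivative.
All the identities and inequalities that we need for $p$ come from inserting suitable
functions into Dynkin's formula for the killed process. Moreover, the jump kernels form a convex cone,
so one can look for the worst kernel and differentiate with respect to it.
We show that a worst kernel violating our estimate would produce an earlier time $u$,
exactly one longest jump before $t$, at which $p$ is at least $p(t)$
while the convolution $p*p$ grows too slowly.

The text is arranged in the following way. Section \ref{secprel} recalls $p$-functions and fully mixed derivatives.
Section \ref{secprob} describes the underlying process and draws the consequences of Dynkin's formula.
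Section \ref{secmain} contains the main theorems, their proofs and the extremal examples.
A few routine calculations are left to the Appendix.

Functions on $[0,\infty)$ are always extended by zero to the negative half-line,
$f*g(x)=\int_0^x f(z)g(x-z)\,dz$, and $\de_y$ is the unit mass at $y$.

\section{Preliminaries: $p$-functions and mixed derivatives}
\label{secprel}

Let $\mu$ be a measure on $(0,\infty]$ with $\int \min(1,y)\,\mu(dy)<\infty$, and put
\begin{equation}
\label{eqdefK}
k(x)=\mu((x,\infty]), \qquad K(t)=\int_0^t k(x)\,dx=\int \min(y,t)\,\mu(dy).
\end{equation}
We use the following facts due to Kingman \cite{Ki64}, \cite{Ki72}. For each such $\mu$ the equation
\begin{equation}
\label{eqvolt}
p(x)+k*p(x)=1, \qquad x\ge 0,
\end{equation}
has a unique continuous solution, and this solution takes values in $[0,1]$.
The functions so obtained are precisely the standard $p$-functions (the reader may take this as a definition).
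They include the diagonal transition functions $p_{ii}$ of all Markov chains on a countable set
that are standard, that is, satisfy $p_{jj}(t)\to 1$ as $t\to 0$ for every state $j$.

Two simple properties of \eqref{eqvolt} will be needed. First, for $c>0$ the function $p(cx)$ corresponds to the
tail $ck(cx)$, and $K(t)$ is then replaced by $K(ct)$. Second (see Appendix),
\begin{equation}
\label{eqstab}
k_n\to k \ \text{in}\ L^1(0,t) \quad \Longrightarrow \quad p_n\to p, \ K_n\to K \ \text{uniformly on}\ [0,t].
\end{equation}
For a given $t>0$ this applies to the finite measures
\begin{equation}
\label{eqapprox}
\mu_n=\1_{[t/n,t)}\,\mu+\mu([t,\infty])\,\de_t,
\end{equation}
because $\int_0^t|k-k_n|\,dx=\int_{(0,t/n)}y\,\mu(dy)\to 0$.

Accordingly, from here to the end of Section \ref{secprob}, $\mu$ is a finite measure on $(0,\infty)$
with total mass $q$. For $f$ locally Lipschitz on $[0,\infty)$, the fully mixed Caputo and RL derivatives
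of \cite{Ko15}, with unit drift and kernel $\mu$, are
\[
D_{\star}f(x)=f'(x)+\int_{(0,x]}(f(x)-f(x-y))\,\mu(dy)+k(x)(f(x)-f(0)),
\]
\begin{equation}
\label{eqRL}
Df(x)=f'(x)+\int_{(0,x]}(f(x)-f(x-y))\,\mu(dy)+k(x)f(x).
\end{equation}
They are defined for almost all $x>0$. With our convention on negative arguments,
\[
Df(x)=f'(x)+\int (f(x)-f(x-y))\,\mu(dy).
\]

By Fubini's theorem, for any $f$ continuous on $[0,\infty)$,
\begin{equation}
\label{eqfub}
k*f(x)=\int_0^x dz \int (f(z)-f(z-y))\,\mu(dy).
\end{equation}
Hence \eqref{eqvolt} says that $p$ is Lipschitz and solves the problem
\begin{equation}
\label{eqDp}
Dp=0, \qquad p(0)=1.
\end{equation}

Our second main object is the function
\[
Q=p*p.
\]
It is continuous on the whole line, and $Q+k*Q=1*p$ by \eqref{eqvolt}. Thus \eqref{eqfub}
shows that $Q\in C^1[0,\infty)$, with
\begin{equation}
\label{eqDQ}
Q'(x)+\int (Q(x)-Q(x-y))\,\mu(dy)=p(x), \qquad Q(0)=0, \quad Q'(0)=1.
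\end{equation}

\section{Probabilistic interpretation and basic inequalities}
\label{secprob}

\subsection{The case of an arbitrary finite kernel}

Consider a particle that starts at $x>0$, moves to the left with unit speed and makes jumps
of size $y$ to the left at rate $\mu(dy)$. If the jumps aimed beyond the origin are interrupted there, the generator is
$-D_{\star}$. If the particle is killed by these jumps, the generator is $-D$.
So \eqref{eqDp} means that $p(x)$ is the probability of reaching the origin by the drift
rather than by an interrupted jump. Sorting the trajectories by the number of jumps gives, for $q>0$,
\begin{equation}
\label{eqseries}
p(x)=\sum_{j\ge 0}\E\left[\pi_j(q(x-S_j))\,\1_{S_j\le x}\right], \qquad \pi_j(r)=e^{-r}\frac{r^j}{j!},
\end{equation}
where $S_j$ is the sum of $j$ independent variables with law $\mu/q$.
Since the speed is one, the occupation density of the particle at $z\in(0,x)$ is $p(x-z)$.
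Dynkin's formula therefore takes the form
\begin{equation}
\label{eqdynkin}
f(x)=f(0)p(x)+\int_0^x p(x-z)Df(z)\,dz
\end{equation}
for any locally Lipschitz $f$. Both formulas are verified analytically in the Appendix.

\begin{prop}
\label{propbasic}
The following statements hold for all $x\ge 0$.

(i) One has $p(x)\ge e^{-K(x)}$. More precisely,
\begin{equation}
\label{eqbloom}
p-e^{-K}=p*\rho, \qquad \rho(x)=\int_{(0,x]}\left(e^{-K(x-y)}-e^{-K(x)}\right)\mu(dy)\ge 0.
\end{equation}

(ii) The entropy inequality holds:
\begin{equation}
\label{eqentropy}
\int_0^x k(z)p(z)p(x-z)\,dz\le -p(x)\log p(x).
\end{equation}

(iii) One has $Q(x)\le xp(x)$. More precisely,
\begin{equation}
\label{eqloop}
xp(x)=Q(x)+\int yQ(x-y)\,\mu(dy).
\end{equation}

(iv) For each $a>0$ there is a probability measure $\om_a$ on $[0,\infty)$, not depending on $x$, such that
$p(a+x)=\int p(x-r)\,\om_a(dr)$.

(v) Let $\sigma$ be a finite signed measure on $(0,\infty)$ with $\mu+\ep\sigma\ge 0$ for small $\ep>0$,
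and let $p_{\ep}$ be the $p$-function of $\mu+\ep\sigma$. Then
\begin{equation}
\label{eqvar}
\frac{d}{d\ep}\Big|_{\ep=0+}p_{\ep}(x)=\int (Q(x-y)-Q(x))\,\sigma(dy).
\end{equation}
\end{prop}

\begin{proof}
Each statement follows from \eqref{eqdynkin} with a suitable $f$.

(i) For $f=e^{-K}$ we have $f(0)=1$. The first and the last terms in \eqref{eqRL} cancel, so $Df=-\rho$.

(ii) Take $f=H(p)$ with $H(r)=-r\log r$. This function is locally Lipschitz by (i), and $f(0)=0$.
By concavity,
\[
H(p(x))-H(p(x-y))\ge H'(p(x))(p(x)-p(x-y)).
\]
We use this for the jumps $y\le x$ and keep the killing term in \eqref{eqRL} as it is. The result is
\[
Df\ge H'(p)Dp+k\,(H(p)-pH'(p))=kp.
\]

(iii) For $f(x)=xp(x)$ we have $f(0)=0$ and $Df(x)=p(x)+\int yp(x-y)\,\mu(dy)$.

(iv) Let $f(x)=p(a+x)$ for $x\ge 0$. By \eqref{eqDp},
\[
Df(x)=\phi(x):=\int_{(x,\infty)}p(a+x-y)\,\mu(dy)\ge 0.
\]
Moreover, $\int_0^{\infty}\phi(x)\,dx=k*p(a)=1-p(a)$.
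So we can take $\om_a(dr)=p(a)\de_0(dr)+\phi(r)\,dr$. This is the law of the length
that is cut off by the interruption when the particle starts at $a$.

(v) For $f=p_{\ep}$ we have $f(0)=1$ and $Df(x)=\ep\int (p_{\ep}(x-y)-p_{\ep}(x))\,\sigma(dy)$.
Hence $p_{\ep}-p=O(\ep)$ uniformly on bounded intervals. Dividing \eqref{eqdynkin} by $\ep$ and letting $\ep\to0$
gives \eqref{eqvar}.
\end{proof}

\begin{remark}
These tools are classical in substance. The lower bound in (i) is Bloomfield's inequality \cite{Bloom}.
The computation in (ii) is a case of the chain rule inequality for Volterra operators,
see \cite{GLS} and \cite{Zach}. Identity \eqref{eqloop} also follows by differentiating
the Laplace transform of $p$, and (iv) is the first passage decomposition of a subordinator \cite{Bert}.
\end{remark}

\subsection{The case $K<1$}

Let us write
\[
\Psi(r)=r(1+\log r).
\]
This function increases on $[e^{-2},\infty)$. For $p(x)=e^{-qx}$ one has $Q(x)=xe^{-qx}$, so that $Q'=\Psi(p)$.
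The next result shows that $Q$ cannot grow more slowly than this as long as $K<1$.

\begin{prop}
\label{propslope}
If $K(u)<1$, then $Q'(u)\ge \Psi(p(u))$.
\end{prop}

\begin{proof}
Suppose that $Q$ is nondecreasing on some interval $[0,x]$. For $0<y\le x$, Proposition \ref{propbasic} (iv) gives
\[
\int_y^x p(z)p(x-z)\,dz=\int Q(x-y-r)\,\om_y(dr)\le Q(x-y).
\]
Consequently
\[
Q(x)-Q(x-y)\le \int_0^{\min(x,y)}p(z)p(x-z)\,dz,
\]
and for $y>x$ this holds with equality. Integrating with respect to $\mu(dy)$ and using
\eqref{eqDQ} and \eqref{eqentropy}, we get $p(x)-Q'(x)\le -p(x)\log p(x)$. Together with
Proposition \ref{propbasic} (i) this yields
\begin{equation}
\label{eqslope}
Q'(x)\ge \Psi(p(x))\ge p(x)(1-K(x)).
\end{equation}
Now $Q'$ is continuous and $Q'(0)=1$. If $Q'$ had a first zero $x\in(0,u]$, then \eqref{eqslope} would give $Q'(x)>0$.
Hence $Q$ increases on $[0,u]$, and \eqref{eqslope} applies at $x=u$.
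\end{proof}

\subsection{Removing the long jumps}
\label{sectilt}

Fix $u>0$. On the interval $(0,u)$ the jumps of size at least $u$ act only as killing, at the rate
\[
b=\mu([u,\infty)).
\]
This killing can be removed by the exponential change of measure familiar from renewal theory \cite{Feller}.
Let $\la\ge 0$ be the unique solution of
\begin{equation}
\label{eqdefla}
\la+\int_{(0,u)}(e^{\la y}-1)\,\mu(dy)=b,
\end{equation}
and put
\[
\tilde\mu(dy)=e^{\la y}\1_{y<u}\,\mu(dy), \qquad \tilde K=\int y\,\tilde\mu(dy), \qquad K_0=\int_{(0,u)}y\,\mu(dy).
\]
Since $e^{\la y}-1\le \la ye^{\la y}$, we have
\begin{equation}
\label{eqtiltbounds}
K_0\le \tilde K, \qquad b\le \la(1+\tilde K).
\end{equation}
Let $\tilde p$ be the $p$-function of $\tilde\mu$, and let $\tilde Q=\tilde p*\tilde p$.

\begin{prop}
\label{proptilt}
(i) One has $p(x)=e^{-\la x}\tilde p(x)$ for $x\in[0,u]$.

(ii) If $\tilde K<1$, then $Q'(u)\ge \Psi(p(u))$.
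\end{prop}

\begin{proof}
(i) By \eqref{eqdefla} the total mass of $\tilde\mu$ is $q-\la$. Hence $f(x)=e^{-\la x}\tilde p(x)$ satisfies
\[
f'(x)=-qf(x)+\int_{(0,u)}f(x-y)\,\mu(dy).
\]
So $Df=0$ on $(0,u)$, and $f=p$ on $[0,u]$ by \eqref{eqdynkin}.

(ii) By (i), $Q(x)=e^{-\la x}\tilde Q(x)$ on $[0,u]$. Propositions \ref{propslope} and \ref{propbasic} (iii),
applied to $\tilde\mu$, give
\[
Q'(u)=e^{-\la u}\left(\tilde Q'(u)-\la \tilde Q(u)\right)
\ge e^{-\la u}\tilde p(u)\left(1+\log\tilde p(u)-\la u\right)=\Psi(p(u)). \qedhere
\]
\end{proof}

\section{Oscillation theorems and examples}
\label{secmain}

\subsection{The main estimate and extremal kernels}

Inequality \eqref{eqmain} will follow from an upper bound for $p$ in terms of the same quantity $K$
that appears in Bloomfield's lower bound.

\begin{theorem}
\label{thK}
For every standard $p$-function and all $t\ge 0$,
\begin{equation}
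\label{eqtwosided}
e^{-K(t)}\le p(t)\le \exp\left(e^{-K(t)}-1\right).
\end{equation}
\end{theorem}

The proof occupies this subsection and the next two.

For an integer $n\ge 3$, let $\CC_n$ be the set of pairs $(\mu,t)$ such that $t>0$ and $\mu$
is a finite measure on $[t/n,t]$. In view of \eqref{eqstab} and \eqref{eqapprox} it suffices to prove
\eqref{eqtwosided} for these pairs. The lower bound is then Proposition \ref{propbasic} (i).
The upper bound says that the functional
\[
\Phi(\mu,t)=1+\log p(t)-e^{-K(t)}
\]
is nonpositive on $\CC_n$. We fix $n$ and assume, on the contrary, that
\begin{equation}
\label{eqcontra}
\sup_{\CC_n}\Phi>0.
\end{equation}

\begin{prop}
\label{propextr}
Under assumption \eqref{eqcontra}, the supremum is attained at a pair $(\mu,t)\in\CC_n$ with $\mu\ne 0$
that has the properties below. Here $Y$ is the largest point of the support of $\mu$, and
\[
u=t-Y, \qquad M=p(t), \qquad K=K(t)=\int y\,\mu(dy), \qquad \ka=Me^{-K}.
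\]

(i) One has $0<u<Y$.

(ii) One has $Q'(u)=\ka$ and $Q(x)\le Q(u)+\ka(x-u)$ for $x\in[0,u]$.

(iii) One has $Q(t-y)=Q(u)+\ka(Y-y)$ for $y=0$ and for all $y$ in the support of $\mu$.
\end{prop}

\begin{proof}
Both $\CC_n$ and $\Phi$ are invariant under scaling, so we may look for a maximizer with $t=1$.
Then only the indices $j\le n$ contribute to \eqref{eqseries} at $x=1$. The sums $S_j$ are at least $1/n$ apart.
Hence, for each realization, at most one index satisfies $0\le 1-S_j<1/n$, and this index is not zero.
For $j\ge 1$ one has $\max \pi_j=\pi_j(j)\le 1/e$. Therefore
\[
p(1)\le \frac1e+\sum_{j=0}^n\,\sup_{r\ge q/n}\pi_j(r),
\]
and the sum tends to zero as $q\to\infty$. Since $\Phi\le 1+\log p(1)$, assumption \eqref{eqcontra} forces the masses
along a maximizing sequence to be bounded. A subsequence of the measures converges weakly on $[1/n,1]$.
Their tails converge almost everywhere and boundedly, so the limit is a maximizer by \eqref{eqstab}.
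It is not the zero measure, because $\Phi(0,1)=0$.

Let $(\mu,t)$ be a maximizer. For $t'\in[Y,t]$ the pair $(\mu,t')$ belongs to $\CC_n$ and $K(t')=K$, so
$p(t')\le M$. Replacing $t$ by the first point of $[Y,t]$ at which $p$ equals $M$, we may assume that
\begin{equation}
\label{eqfirst}
p<M \quad \text{on}\ [Y,t).
\end{equation}
Suppose that $t\ge 2Y$. By \eqref{eqDp}, $p$ is continuously differentiable on $(Y,\infty)$, and
\[
p'(t)=\int (p(t-y)-M)\,\mu(dy)<0,
\]
since all the points $t-y$ lie in $[Y,t)$. Then $p>M$ just to the left of $t$, contrary to \eqref{eqfirst}.
Thus $u<Y$, that is, $u<t/2$.

Next we vary the kernel. By \eqref{eqvar}, the derivative of $\Phi$ in the direction of a signed measure $\sigma$
on $[t/n,t]$ equals
\[
\frac1M\int \left(Q(t-y)-Q(t)+\ka y\right)\sigma(dy).
\]
The choice $\sigma=\de_y$ shows that the integrand is nonpositive for all $y\in[t/n,t]$.
The choice $\sigma=-\mu$ then shows that it vanishes $\mu$-almost everywhere, and hence, by continuity,
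on the support of $\mu$. In particular $Q(t)=Q(u)+\ka Y$. This proves (iii), as well as the inequality
\[
Q(x)\le Q(u)+\ka(x-u), \qquad 0\le x\le t-t/n.
\]
Here $u<t/2<t-t/n$. If $u$ were zero, we would get $1=Q'(0)\le \ka$, whereas $\ka\le e^{-K}<1$.
So $u$ is an interior maximum point of $Q(x)-\ka x$, which completes the proof of (i) and (ii).
\end{proof}

From now on $(\mu,t)$ is this pair, and $b$, $\la$, $\tilde\mu$, $\tilde K$, $K_0$ are the objects of
Section \ref{sectilt} for $u=t-Y$. Since $u<Y$, both $b$ and $\la$ are positive.
The key step is to compare identity \eqref{eqloop} at the two times $t$ and $u$.

\begin{prop}
\label{propback}
One has $p(u)\ge M$. Moreover,
\begin{equation}
\label{eqback}
p(u)-M\ge \frac{Y-u}{Y+u}\,\min(A,B),
\end{equation}
where
\[
A=p(u)-\ka(1+K_0)-bQ(u), \qquad B=p(u)-\ka(1+K).
\]
\end{prop}

\begin{proof}
Put $G(y)=Q(u)-Q(u-y)-\ka y$. By Proposition \ref{propextr} (ii), $G\ge 0$ on $(0,u]$.
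On $[u,\infty)$ the function $G(y)=Q(u)-\ka y$ is decreasing.

Identity \eqref{eqloop} at $t$, identity \eqref{eqloop} at $u$ and equation \eqref{eqDQ} at $u$
give, with the help of Proposition \ref{propextr},
\begin{align}
tM&=Q(u)+\ka Y+\int y\left(Q(u)+\ka(Y-y)\right)\mu(dy), \label{eqa}\\
up(u)&=Q(u)+\int yQ(u-y)\,\mu(dy), \label{eqb}\\
p(u)&=\ka+\int (Q(u)-Q(u-y))\,\mu(dy). \label{eqc}
\end{align}
Multiply \eqref{eqc} by $Y$, add \eqref{eqb} and subtract \eqref{eqa}. Since $t=u+Y$, the result is
\begin{equation}
\label{eqkey}
t(p(u)-M)=\int (Y-y)G(y)\,\mu(dy)=\int_0^Y F(x)\,dx,
\end{equation}
where $F(x)=\int_{(0,x)}G\,d\mu$.

By \eqref{eqc}, $\int G\,d\mu=B$. Subtracting $\int_{[u,Y]}G\,d\mu=bQ(u)-\ka(K-K_0)$, we find $F(u)=A$.
We have $F\ge 0$ on $(0,u]$, and in particular $A\ge 0$. Now let $x\in[u,Y]$.
If $G(x)\ge 0$, then $G\ge 0$ on $[u,x]$ and $F(x)\ge A$.
If $G(x)<0$, then $G<0$ on $[x,Y]$ and $F(x)\ge B$.
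Thus \eqref{eqkey} implies \eqref{eqback}.

Finally, $\ka(1+K)=M(1+K)e^{-K}\le M$, so that $B\ge p(u)-M$. If $p(u)-M$ were negative,
\eqref{eqback} would give
\[
p(u)-M\ge \frac{Y-u}{Y+u}\,(p(u)-M),
\]
which is impossible because $0<u<Y$.
\end{proof}

It remains to reach a contradiction. The argument depends on the size of $\tilde K$.

\subsection{The case $\tilde K<1$}

The inequality $\Phi(\mu,t)>0$ means that $\Psi(M)>\ka$. In particular $M>1/e$, so $\Psi$ increases on $[M,1]$.
Propositions \ref{propextr} (ii), \ref{proptilt} (ii) and \ref{propback} now give
\[
\ka=Q'(u)\ge \Psi(p(u))\ge \Psi(M)>\ka,
\]
a contradiction.

\subsection{The case $\tilde K\ge 1$}

Here we use $(\tilde\mu,u)$ as a competitor. This pair belongs to $\CC_n$, since $\tilde\mu$ is carried by
$[t/n,u)\subset[u/n,u]$. By Proposition \ref{proptilt} (i), the inequality $\Phi(\tilde\mu,u)\le\Phi(\mu,t)$ reads
\begin{equation}
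\label{eqcomp}
\la u+\log\frac{p(u)}{M}\le e^{-\tilde K}-e^{-K}.
\end{equation}
The left-hand side is positive, so $w=K-\tilde K>0$. Let us introduce the notation
\[
c=1+\tilde K, \qquad \eta=ce^{-\tilde K}, \qquad v=1-e^{-w}, \qquad z=bu, \qquad g=\eta v-z.
\]
The assumption $\tilde K\ge 1$ enters only through the bounds
\begin{equation}
\label{eqnum}
c\ge 2, \qquad \eta\le \frac2e<\frac34.
\end{equation}
Note also that $we^{-w}\le v\le \min(w,1)$.

Multiply \eqref{eqcomp} by $c$. The right-hand side becomes $\eta v$, and $c\la u\ge z$ by \eqref{eqtiltbounds}.
Since $\log r\ge 1-1/r$, we obtain
\begin{equation}
\label{eqg}
g\ge 2\left(1-\frac{M}{p(u)}\right)\ge 0.
\end{equation}
In particular $0<z\le \eta v<w$.

We now estimate the two factors in \eqref{eqback} from below. We know that $\ka\le e^{-K}p(u)$,
$K_0\le\tilde K$ and $Q(u)\le up(u)$. Hence
\[
\frac{A}{p(u)}\ge 1-ce^{-K}-z=1-\eta(1-v)-z=1-\eta+g,
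\]
\[
\frac{B}{p(u)}\ge 1-(c+w)e^{-K}=1-\eta(1-v)-\frac{\eta}{c}\,we^{-w}\ge 1-\eta+\frac{\eta v}{2}.
\]
As $0\le g\le\eta v$, both quantities are at least $1/4+g/2$. Furthermore,
$w\le K-K_0\le bY$, so that $Y/u\ge w/z$ and
\[
\frac{Y-u}{Y+u}\ge \frac{w-z}{w+z}>0.
\]
Combining these estimates with \eqref{eqback} and \eqref{eqg}, we arrive at
\[
g\ge \left(\frac12+g\right)\frac{w-z}{w+z},
\]
which is equivalent to $4gz\ge w-z$. But $w-z\ge v-z=g+(1-\eta)v>g+v/4$. Therefore
\begin{equation}
\label{eqlast}
4g\left(z-\frac14\right)>\frac v4.
\end{equation}
This forces $z>1/4$, and hence $0<\eta v-1/4\le 3v/4-v/4=v/2$. By the inequality between the arithmetic and geometric means,
\[
4g\left(z-\frac14\right)\le \left(g+z-\frac14\right)^2=\left(\eta v-\frac14\right)^2\le \frac{v^2}{4}\le \frac v4,
\]
in contradiction with \eqref{eqlast}.

Thus \eqref{eqcontra} is impossible in both cases, and Theorem \ref{thK} is proved. \qed

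\begin{remark}
Every nonnegative, nonincreasing function $k$ on $(0,\infty)$ that is integrable near zero coincides
almost everywhere with a tail \eqref{eqdefK}. So Theorem \ref{thK} is also a two-sided bound for the solution of the
Volterra equation \eqref{eqvolt} with any such kernel. No convexity of $k$ is required.
\end{remark}

\subsection{Davidson's diagram}

Let us first recall Davidson's example. Take $\mu=q\de_s$ with $q,s>0$, and put $m=e^{-qs}$. By \eqref{eqseries},
\begin{equation}
\label{eqexample}
p(x)=e^{-qx}, \qquad p(s+x)=(m+qx)e^{-qx}, \qquad 0\le x\le s.
\end{equation}
Thus $p$ decreases to the value $m$ at $s$, and then increases to the value $e^{m-1}$ at the point
\begin{equation}
\label{eqpeak}
t^*=s+\frac{1-e^{-qs}}{q}<2s.
\end{equation}
This is the only maximum point of $p$ on $[s,2s]$. Since $K(x)=qs$ for $x\ge s$,
the lower bound in \eqref{eqtwosided} is attained at $s$ and the upper bound at $t^*$.

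\begin{theorem}
\label{thdav}
(i) Every standard $p$-function, and in particular every diagonal transition function of a standard Markov chain, satisfies
\[
p(t)\le e^{p(s)-1}, \qquad 0\le s\le t.
\]

(ii) If $p(s)<1$, equality holds if and only if $\mu=q\de_s$ for some $q>0$ and $t$ is given by \eqref{eqpeak}.

(iii) The pairs $(m,M)=(\min_{[0,1]}p,\,p(1))$ arising from standard $p$-functions are exactly those with
\[
0<m\le 1, \qquad m\le M\le e^{m-1}.
\]
Consequently $I(M)=\max(0,1+\log M)$ for $0<M\le 1$, and $\nu_0=1/e$.

(iv) The values of $I(M)$ and $\nu_0$ do not change if only Markov chains with finitely many states are allowed in \eqref{eqdefnu}.
\end{theorem}

\begin{proof}
(i) Using both bounds of Theorem \ref{thK}, we get
\begin{equation}
\label{eqchain}
1+\log p(t)\le e^{-K(t)}\le e^{-K(s)}\le p(s).
\end{equation}

(ii) Suppose that equality holds and $p(s)<1$. Then $0<s<t$, $\mu\ne 0$, and all the inequalities in \eqref{eqchain} are equalities.
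From $K(t)=K(s)$ we get $\mu((s,\infty])=0$. Apply \eqref{eqbloom} to the measures \eqref{eqapprox}
and let $n\to\infty$. By \eqref{eqstab} and Fatou's lemma,
\[
0=p(s)-e^{-K(s)}\ge \int_{(0,s)}\mu(dy)\int_y^s p(s-x)\left(e^{-K(x-y)}-e^{-K(x)}\right)dx.
\]
The inner integrand is continuous and nonnegative, and it is positive at $x=y$. Hence $\mu((0,s))=0$, so that $\mu=q\de_s$.

On $[s,2s]$ the value $e^{m-1}$ is taken only at $t^*$. For $t>2s$, equation \eqref{eqDp} gives
\[
p(t)=e^{-q(t-2s)}p(2s)+\int_{2s}^t qe^{-q(t-x)}p(x-s)\,dx.
\]
This is less than $e^{m-1}$, because $p(2s)<e^{m-1}$ and, by (i), $p\le e^{m-1}$ on $[s,\infty)$.
So $t=t^*$. The converse was checked in \eqref{eqexample}.

(iii) The conditions are necessary by (i) and the positivity of $p$. The pair $(1,1)$ comes from $\mu=0$.
Let $0<m<1$. In example \eqref{eqexample}, as $t$ runs over $[s,t^*]$, the value $p(t)$ runs over $[m,e^{m-1}]$,
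while $\min_{[0,t]}p=m$. It remains to rescale $t$ to $1$.

(iv) Consider the cyclic chain on $\{0,1,\dots,N\}$ that jumps from $0$ to $1$ at rate $q$,
and from each other state to the next one (from $N$ to $0$) at rate $N/s$.
For $p_N=p_{00}$, the measure $\mu$ is $q$ times the Gamma law with mean $s$ and variance $s^2/N$.
By \eqref{eqstab}, $p_N$ converges to the $p$-function of $q\de_s$, uniformly on bounded intervals.

The case $M=1$ is trivial. Given $0<M<1$, choose $m=e^{-qs}$ with $\max(0,1+\log M)<m<M$.
For large $N$ we have $p_N(s)<M<p_N(t^*)$, so $p_N(t_N)=M$ for some $t_N\in(s,t^*)$. Moreover,
$\min_{[0,t_N]}p_N\le p_N(s)\to m$. Rescaling $t_N$ to $1$ and letting $m$ decrease to $\max(0,1+\log M)$ completes the proof.
\end{proof}

\section{Appendix}

Here we verify \eqref{eqstab}, \eqref{eqseries} and \eqref{eqdynkin}.

Subtracting equations \eqref{eqvolt} for $k$ and $k_n$ gives
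\[
p-p_n=-k*(p-p_n)+(k_n-k)*p_n.
\]
Choose $\theta>0$ with $\int_0^t e^{-\theta x}k(x)\,dx\le 1/2$, and let $d_n=\max_{[0,t]}e^{-\theta x}|p(x)-p_n(x)|$.
Since $0\le p_n\le 1$, we get $d_n\le d_n/2+\|k_n-k\|_{L^1(0,t)}$. This proves \eqref{eqstab} for $p$.
For $K$ it is obvious.

Let now $\mu$ be a finite measure on $(0,\infty)$, and let $e_q(x)=e^{-qx}$ for $x\ge 0$.
Problem \eqref{eqDp} is equivalent to $p=e_q+e_q*\mu*p$.
Its solution by iteration is
\[
p=\sum_{j\ge 0}\mu^{*j}*e_q^{*(j+1)}, \qquad e_q^{*(j+1)}(x)=\frac{x^j}{j!}\,e^{-qx},
\]
which is \eqref{eqseries}.

Finally, let $f$ be locally Lipschitz on $[0,\infty)$. By \eqref{eqfub}, $1*Df=f-f(0)+k*f$.
Convolving with $p$ and using \eqref{eqvolt}, we obtain
\[
1*(p*Df)=(p+k*p)*f-f(0)\,(1*p)=1*(f-f(0)p).
\]
The functions $p*Df$ and $f-f(0)p$ are continuous, so they coincide. This is \eqref{eqdynkin}.

\end{document}
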